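# Levels in Arrangements of Polynomial and Conic Curves Have Near-Linear Complexity

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $\Gamma$ be a set of $n$ graphs of polynomials of fixed degree, or of $n$ arcs of circles or other conics, in general position. We prove that every level of the arrangement of $\Gamma$ has $O(n^{1+\varepsilon})$ vertices, for every $\varepsilon>0$. The exponent is optimal. The best previous exponent, even for parabolas and circles, was $40/27\approx1.482$. A near-linear bound had been announced only for lines, and it fails for pseudolines. Our proof does not cut the curves into pseudo-segments. It combines a version of Lovász's lemma for non-crossing curves with a multiscale argument that removes crossings, one derivative at a time. As applications, we obtain near-optimal approximations of levels, and a near-linear bound on the number of changes of the median of polynomially moving points.

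## 1. Introduction

**Levels.** The *level* of a point in an arrangement of function graphs is the number of graphs strictly below it. The *$k$-level* is the closure of the set of points of level $k$ that lie on the graphs. Bounding its complexity is the dual form of the $k$-set problem of Lovász [Lov71] and Erdős et al. [ELSS73].

Since good bounds were unavailable, many constructions replace a level by a coarser substitute. Matoušek [Mat90] did this for lines, and Har-Peled, Kaplan and Sharir [HKS16] did it for planes in three dimensions. The latter construction begins by averaging, to find a nearby level of low complexity. This paper concerns the question that such averaging avoids: how complex can a prescribed level be?

**Lines and pseudolines.** For $n$ lines, Dey [Dey98] proved the bound $O(n^{4/3})$, and Tóth [Tót01] constructed levels with $ne^{\Omega(\sqrt{\log n})}$ vertices. In 2026 a preprint of OpenAI [Ope26] lowered Dey's exponent, and Gu [Gu26] announced the bound $n^{1+o(1)}$. On the other hand, Holmsen and Lee [HL26] constructed pseudoline arrangements with a level of complexity $\Omega(n^{1.27})$. Thus a bound on the number of crossings per pair of curves cannot imply a near-linear bound.

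**Curves.** Tamaki and Tokuyama [TT98] bounded levels of parabolas by cutting them into pseudo-segments, and Chan [Cha03, Cha05] developed and strengthened this approach. Sharir and Zahl [SZ17] obtained $O(n^{5/3}\operatorname{polylog}n)$ for algebraic curves. Most recently, Chan and Zheng [CZ26] reached the exponent $40/27+\varepsilon$ for parabolas and circular arcs.

### 1.1. Our results

An *arc* is a continuous function on a compact interval. Two functions *cross* over an interval if their difference takes both a positive and a negative value there.

A finite family of arcs has *order at most $d$* if each arc $u$ has continuous functions $u_0=u,u_1,\dots,u_d$ on its domain, with $u_0,\dots,u_{d-1}$ continuously differentiable, such that any two arcs $u,v$ satisfy the following on their common domain:

- $\operatorname{sign}(u_s'-v_s')=\operatorname{sign}(u_{s+1}-v_{s+1})$ for $0\le s<d$;
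- $u_d$ and $v_d$ do not cross.

Polynomials of degree at most $d$ have order at most $d$, and conic arcs have order at most $4$ (Section 4.1).

A *$(d,p)$-family* is a finite set of continuous functions on a common compact interval, called *curves*. Each curve consists of at most $p$ arcs, and all these arcs together have order at most $d$. We assume general position: two curves meet finitely often and cross wherever they meet, and no three are concurrent.

**Theorem 1.1.** *For fixed $d$, $p$ and $\varepsilon>0$, every level in the arrangement of a $(d,p)$-family of $n$ curves has $O(n^{1+\varepsilon})$ vertices.*

The constant produced by the proof is enormous. The theorem does not cover all algebraic curves of bounded degree, and that case remains open.

**Sketch of our technique.** Suppose that a level has polynomially more than $n$ vertices. We first find a long range of scales in which a typical curve keeps returning to the level, and in which shrinking an interval by a factor $m$ reduces the number of curves meeting the level by a factor much smaller than $m$.

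The main tool applies to curves that keep returning and have monotone differences. It extracts a pairwise non-crossing subfamily that still meets the level in many intervals. The $(d-1)$st derivatives have monotone differences, so we can uncross them. The $(d-2)$nd derivatives then have monotone differences, and so on. After $d$ rounds nothing crosses, and Rolle's theorem and a potential argument show that such a subfamily cannot meet the level so often.

**Related ideas.** The packing formulation (Theorem 3.1) is Gu's, who proved it for lines. We know [Gu26] only through the accounts in [CQW26, HL26]. We use no result from it, and cannot say how far the arguments overlap for lines. Lemma 3.3 adapts Lovász's lemma [Lov71]. Pseudolines with monotone differences were studied, under the name *approaching*, by Felsner, Pilz and Schnider [FPS22]. Lemma 2.6 uses the principle that a measure which is locally a product in two directions must be spread out. This is inspired by the high entropy method of Einsiedler and Katok [EK03] and by Hochman's work on entropy growth [Hoc14].

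**Paper organization.** Section 2 proves the uncrossing theorem, without reference to levels. Section 3 deduces Theorem 1.1, and Section 4 gives the applications.

## 2. Uncrossing approaching functions

A finite family of continuous functions is *approaching* over an interval if it has a linear order $\prec$ such that $G-F$ is nondecreasing there whenever $F\prec G$. The result of this section is Theorem 2.8.

### 2.1. Preliminaries

Fix a complete tree of intervals in which every internal node is partitioned into $b\ge2$ children, and fix a finite set of curves. For every internal node $I$ and curve $F$ we are given a probability distribution on the children of $I$. This defines a random descent in the tree. Let $p(J\mid I,F)$ be the probability that the descent from $I$ reaches $J$.

Entropies are in base $b$. Fix $\kappa\in(0,1]$ and a set of *bad* pairs $(I,F)$, which includes all pairs whose distribution on children has entropy less than $\kappa$.

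**Definition 2.1.** A *system* of height $L$ consists of a root node $X_0$ and a probability distribution on curves. Draw a curve $F$, and let $X_0\supset X_1\supset\dots\supset X_L$ be its descent. The *defect* of the system is
$$\frac1L\sum_{i<L}\Big(1-H(X_{i+1}\mid X_i)+\Pr[(X_i,F)\text{ is bad}]\Big).$$
A *subsystem* is a system whose root is reached with positive probability by each of its curves in the given system, and which ends no deeper than the given system.

We often use the following form of Markov's inequality. If $Y$ has distribution $P$ and $\Omega\ge0$, then
$$\Pr\Big[\Omega(Y)>\lambda P(Y)\sum_y\Omega(y)\Big]\le1/\lambda. \tag{2.1}$$

**Lemma 2.2.** *In any system,*
$$\Pr\big[p(X_{i+\ell}\mid X_i,F)>b^{-3\kappa\ell/4}\big]\le\frac8\ell\sum_{a=i}^{i+\ell-1}\Pr[(X_a,F)\text{ is bad}]+O\Big(\frac1{\kappa^2\ell}\Big).$$

*Proof.* The first term bounds the probability that more than $\ell/8$ of the pairs are bad. Otherwise their entropies sum to at least $7\kappa\ell/8$. These entropies are the conditional means of the variables $-\log_bp(X_{a+1}\mid X_a,F)$. Each variable exceeds $1+z$ with conditional probability at most $b^{-z}$, so its conditional variance is $O(1)$. Apply Chebyshev's inequality to the martingale of deviations. ∎

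### 2.2. Construction

We are given a system of height $L$ and defect at most $\delta$. Each curve carries a function, which we denote by the same letter, and these functions are approaching over the root. Our goal is a subsystem of defect at most $4\delta$ whose functions do not cross.

**Parameters.** We assume that $\delta$ is small in terms of $\kappa$, and put $R=\lceil3000/\delta^2\rceil$. We then choose, in this order, a large integer $T$, a small $\eta>0$, an integer $B$ specified below, and a large integer $K$. Each choice may depend on $b$ and on the earlier choices. Put
$$m=b^T,\qquad D=\lfloor\delta KT\rfloor,\qquad N=b^D,\qquad N_1=\lceil N^\delta\rceil,\qquad Q=R\Big\lceil\frac{2K\log_2m}{R}\Big\rceil.$$
The height $L$ is much larger than all of these. In this section, constants in $O(\cdot)$ are absolute.

**Predicting the descent.** A *test of depth $i$* asks whether $F(t)\ge y$, where $y$ is real and $t$ is an endpoint of a node of the system of depth at most $i$. For a node $I$ of depth $i\le L-T$, call its $m$ descendants of depth $i+T$ its *successors*. For a partition $\Pi$ of the curves, let
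$$e_I(\Pi)=\mathbb E\Big[\sum_\xi\Pr[X_{i+T}=\xi\mid X_i=I,\Pi(F)]^2\ \Big|\ X_i=I\Big]\in[0,1].$$
Let $\Pi_I$ maximize this among partitions defined by at most $B$ tests of depth $i+B$. Let $e(B)$ be the mean of this maximum over uniform $i$ and $I=X_i$.

The function $e$ is nondecreasing. Hence, for any prescribed map $B\mapsto B^*>B$, one of the first $\lceil1/\eta\rceil$ iterates of $1$ satisfies
$$e(B^*)-e(B)\le\eta. \tag{2.2}$$
We take $B^*$ sufficiently large in terms of $B$ and $K=K(B)$, and fix such a $B$. The finitely many candidates for $B$ do not depend on the system, so $L$ can be chosen in advance.

**The window and the sample.** Choose $i_0$ uniformly from $\{0,\dots,L-KT-D\}$, and put
$$I_j=X_{i_0+jT}\quad(0\le j\le K),\qquad J_j=X_{i_0+jT+\lceil\delta T\rceil}\quad(0\le j<K).$$
Thus $I_j\supset J_j\supset I_{j+1}$. We write $P$ for probability conditioned on $(i_0,I_0)$, and define all the objects below under this conditioning. The symbols $\Pr$ and $\mathbb E$ also average over $(i_0,I_0)$.

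Given $I_K$, draw $F_1,\dots,F_N$ independently from the conditional distribution of $F$. We may take $F=F_\iota$, with $\iota$ uniform.

A *clique* is a set of sample members that pairwise cross over $I_K$. Independently of $\iota$, select a maximal collection of disjoint cliques of size $N_1$. We will show that they cover little of the sample.

**Rounding.** Form one partition from two kinds of tests.

- Take the tests defining $\Pi_I$, for all possible nodes $I=I_0,\dots,I_{K-1}$.
- For each possible $I_K$ and each of its endpoints $t$, take $O(N^3)$ thresholds at $t$. Choose them so that, for the distribution of $F(t)$ given $I_K$, each resulting interval has mass at most $N^{-3}$ or contains just one support point.

This uses at most $B^*$ tests, of depth at most $i_0+B^*$. Replace each curve $G$ by a fixed representative $\bar G$ of its cell. With probability $1-O(1/N)$, all pairs in the sample that cross over $I_K$ still cross after rounding.

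For a node $I=I_j$ and a cell $\omega$ of $\Pi_I$, put $p_\omega(\xi)=P[I_{j+1}=\xi\mid I_j=I,F\in\omega]$. By (2.2), orthogonality of conditional expectations, and Cauchy–Schwarz,
$$\mathbb E\sum_\xi\big|P[I_{j+1}=\xi\mid I_j,\bar F]-p_{\omega(F)}(\xi)\big|\le\sqrt{2m\eta}. \tag{2.3}$$

**Classes.** Let $\nu$ be the unweighted average, over the possible $I_K$, of the conditional distributions of $\bar F$. Assign to each $G$ in its support the number $\nu\{G':G'\prec G\}+\nu(G)/2$. A *class of depth $q$* consists of the curves whose numbers lie in one dyadic interval of length $2^{-q}$. Classes are intervals in the order $\prec$. Write $\mathcal A_q$ for the class of depth $q$ that contains $\bar F$.

The other curves in the depth-$Q$ class of any given curve have total $\nu$-mass at most $4\cdot2^{-Q}$. So two distinct rounded sample members share such a class with probability at most $4N^2m^K2^{-Q}=o(1)$, as $K\to\infty$.

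If this happens, or if rounding destroys a crossing, declare $\mathcal K$ undefined. Otherwise, let $\mathcal K$ be the rounded version of the selected clique containing $\iota$, if there is one.

### 2.3. Analysis

Call a successor $\xi$ of $I_j$ *likely* if $p_{\omega(F)}(\xi)\ge m^{-2}$. Step $j$ is *regular* if $j\le K-B$ and both of the following hold:

- (a) $P[I_{j+1}\mid I_j,\bar F]\le m^{-\kappa/2}$;
- (b) $I_{j+1}$ is likely, and there are likely successors outside $J_j$ on both of its sides.

**Lemma 2.3.** *The expected number of irregular steps is at most $20\delta K$.*

*Proof.* By Lemma 2.2, outside an event of probability $18\delta$ we have
$$p(I_{j+1}\mid I_j,F)\le m^{-3\kappa/4}\quad\text{and}\quad p(J_j\mid I_j,F)\le m^{-3\kappa\delta/4}.$$
By (2.1), condition (a) then fails with probability at most $m^{-\kappa/4}$. The successor $I_{j+1}$ is unlikely with probability at most $1/m$. If it is likely and (b) fails, then $J_j$ is the first or last node of its depth that contains a likely successor. These two nodes are determined by $I_j$ and $F$, so this case contributes at most $2m^{-3\kappa\delta/4}$. ∎

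From here until Section 2.4 all curves are rounded, and we omit the bars.

A depth $q\in\{0,R,\dots,Q-R\}$ is *branching* if $\mathcal K$ is defined, at least a $1/R$ fraction of $\mathcal K\cap\mathcal A_q$ precedes $\mathcal A_{q+R}$, and at least a $1/R$ fraction follows it. In that case choose $F^-$ and $F^+$ uniformly from these two parts, respectively.

**Lemma 2.4.** *Given that $\mathcal K$ is defined, with probability at least $0.99$ there are at least $K'=\lceil\delta^2Q/(6R)\rceil$ branching depths.*

*Proof.* The curve $F$ is uniform in $\mathcal K$. The quantities
$$z_q=\log_2\frac{|\mathcal K\cap\mathcal A_q|}{|\mathcal K\cap\mathcal A_{q+R}|}$$
sum to $\log_2N_1\ge\delta^2Q/3$.

Condition on $\mathcal K$ and $\mathcal A_q$. There are $2^R$ subclasses, and $x\log_2(1/x)\le1$, so $\mathbb E(z_q-R)^+\le1$. The non-branching subclasses consist of at most two exceptional ones, each contributing at most $1$ to $\mathbb Ez_q$, and others of total proportion at most $2/R$. Hence
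$$z_q\le R\cdot\mathbf 1[q\text{ is branching}]+z_q',\qquad z_q'\ge0,\quad\mathbb Ez_q'\le5.$$
With probability at least $0.99$, we have $\sum z_q'\le500Q/R\le\delta^2Q/6$. ∎

The next lemma says that the distributions of $F^\pm$ hardly depend on the next step of the descent.

Fix $q$ and $j\le K-B$. Consider a node $I$, a cell $\omega$ of $\Pi_I$, and a class $\mathcal A'$ of depth $q+R$. Let $E$ be the event that $q$ is branching, $I_j=I$, and $\mathcal A_{q+R}=\mathcal A'$. Define the following unnormalized measures.

- $\sigma^\pm$ is the distribution of $F^\pm$ on the event $E\cap\{F^\pm\in\omega\}$.
- $\Theta_\xi$ is the distribution of $(F^-,F,F^+)$ on the event $E\cap\{I_{j+1}=\xi\}\cap\{F^-,F,F^+\in\omega\}$.
- $\Theta_\xi^\pm$ are the marginals of $F^\pm$ under $\Theta_\xi$.

Put
$$\mathcal E=\sum_{I,\omega,\mathcal A',\xi,\pm}\big\|\Theta_\xi^\pm-p_\omega(\xi)\sigma^\pm\big\|_1.$$
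Let $\mathcal S$ be the probability that $q$ is branching and $\mathcal K\cap\mathcal A_q$ meets more than one cell of $\Pi_{I_j}$.

**Lemma 2.5.** *On average over $q$, $j\le K-B$ and $(i_0,I_0)$,*
$$\mathcal E+\mathcal S=O\Big(BR^2/Q+R2^R\big(K^{-1/2}+\sqrt{m\eta}\big)\Big).$$

*Proof.* No test of $\Pi_{I_j}$ uses an abscissa interior to $I_K$. At any other abscissa, the values of the clique members are monotone in $\prec$. So one test splits the clique members of at most one class at each depth, and these classes are nested.

If such a class has a branching subclass, each of its subclasses contains at most a $1-1/R$ fraction of its clique members. Thus the expected number of branching depths at which the test splits $\mathcal K\cap\mathcal A_q$ is at most $\sum_{a\ge0}(1-1/R)^a=R$. The average of $\mathcal S$ is therefore at most $BR^2/Q$.

At a cost of $2\mathcal S$, we may drop from $\Theta_\xi^\pm$ the requirement that the other two curves lie in $\omega$. Fix a sign and one of the $2^R$ positions of $\mathcal A_{q+R}$ inside $\mathcal A_q$. This position and $F^\pm$ determine $\mathcal A_{q+R}$.

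On the event that $q$ is branching and this position occurs, the distribution of $(I_K,F^\pm)$ has a density $\varphi\le R$ with respect to that of $(I_K,F)$. Indeed, given the sample, any particular index is chosen for $F^\pm$ with probability at most $R/N$.

Let $\varphi_j$ be the conditional expectation of $\varphi(I_K,F)$ given $(I_j,F)$. The contribution of this sign and position to $\mathcal E$ is, in expectation, at most $\mathbb E|\varphi_{j+1}-\varphi_j|$ plus $R$ times the left side of (2.3). The $\varphi_j$ form a martingale bounded by $R$, so $\sum_j\mathbb E|\varphi_{j+1}-\varphi_j|\le R\sqrt K$. ∎

**Neighborhoods.** For a class $\mathcal A$, let $V_{\mathcal A}(I)$ be the increase over $I$ of the difference between its last and first members. This is additive in $I$, and it bounds the variation over $I$ of the difference of any two members.

With $(\tilde I_K,\tilde F)$ an independent copy of $(I_K,F)$, define the following function of $F$:
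$$M(\mathcal A,I,W)=P\Big[\tilde I_K\subseteq I,\ \tilde F\in\mathcal A,\ \min_I|\tilde F-F|\le WV_{\mathcal A}(I)\Big].$$
For a successor $\xi$ of $I_j$, let $J$ be its ancestor at the depth of $J_j$, and put
$$\rho(\mathcal A,\xi)=\min\{m,\ V_{\mathcal A}(J)/V_{\mathcal A}(\xi)\},$$
with value $m$ if the denominator vanishes. By additivity,
$$\sum_\xi\rho(\mathcal A,\xi)^{-1}\le1+b^{\lceil\delta T\rceil}\le m^{2\delta}. \tag{2.4}$$

Given $(q,j)$, abbreviate $\mathcal A=\mathcal A_q$, $\mathcal A'=\mathcal A_{q+R}$, $I=I_j$, $\xi=I_{j+1}$ and $\rho=\rho(\mathcal A',\xi)$. Since $\rho V_{\mathcal A'}(\xi)\le V_{\mathcal A}(I)$, we always have
$$M(\mathcal A',\xi,\rho)\le M(\mathcal A,I,1). \tag{2.5}$$
Say that $(q,j)$ *fails* if $q$ is branching, step $j$ is regular, $V_{\mathcal A'}(\xi)>0$, and some power of two $W\in[1,m]$ violates the stronger inequality
$$M(\mathcal A',\xi,\rho)\le\frac{m^{2\delta-\kappa/2}}W\,M(\mathcal A,I,W). \tag{2.6}$$

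**Lemma 2.6.** *The expected fraction of pairs $(q,j)$ that fail is at most $\delta^4$.*

*Proof.* Fix $W$. Define $M^*$ like $M(\mathcal A,I,W)$, with the additional requirement $\tilde I_K\subseteq\xi$. These quantities sum over $\xi$ to $M(\mathcal A,I,W)$. By (2.1) and (a), outside an event of probability $m^{-\delta}$, a regular step satisfies
$$M^*\le m^{\delta-\kappa/2}M(\mathcal A,I,W).$$
By (2.4) and (a), the probability of a regular step with $\rho<2$ is at most $2m^{2\delta-\kappa/2}\le m^{-\delta}$. At a further cost of $\mathcal S$, we may assume that $F^-,F,F^+$ lie in one cell $\omega$.

It remains to bound the probability that, under these conditions,
$$M(\mathcal A',\xi,\rho)>\lambda M^*,\qquad\lambda=m^\delta/W. \tag{2.7}$$
The left side is at most $M^*$, so we may assume $W>m^\delta\ge4$.

*Two successors.* Fix $I,\omega,\mathcal A',\xi$, and put $V=V_{\mathcal A'}(J)/4>0$. Since $\rho\ge2$, one of the two components of $J\setminus\xi$ has $V_{\mathcal A'}$-measure at least $V$. Assume it is the right one. The other case follows by replacing each $G(t)$ with $-G(-t)$, which preserves $\prec$.

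By (b), there is a likely successor $\xi'$ to the right of $J$. Let $s$ be the right endpoint of $\xi$, and $t$ the left endpoint of $\xi'$. Let $G_0$ be the first member of $\mathcal A'$, and put
$$a=(F^--G_0)(s),\qquad y=(F-G_0)(s),\qquad c=(F^+-G_0)(t).$$
The curves $F^-,F,F^+$ pairwise cross over $I_K$. The function $F^--G_0$ is nonincreasing, while $F^+-G_0$ increases by at least $V$ over $[s,t]$. Consequently,
$$\begin{aligned}I_K\subseteq\xi\ &\Longrightarrow\ a\le y\ \text{ and }\ y+V\le c,\\ I_K\subseteq\xi'\ &\Longrightarrow\ c\le a.\end{aligned}\tag{2.8}$$
In both cases $|a-c|\le V_{\mathcal A}(I)$, since $F^-$ and $F^+$ agree somewhere in $I$.

*The value $y$ is spread out.* Put $\pi=\Theta_\xi/p_\omega(\xi)$ and $\pi'=\Theta_{\xi'}/p_\omega(\xi')$. Write $|\pi|$ for total mass. Let $e$ be the sum of the $\ell_1$-distances between their $F^-$-marginals and between their $F^+$-marginals. Consider
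$$\Phi(h)=\pi[a\le h<c]+\pi'[c\le h<a].$$
By (2.8),
$$\Phi(h)=\big(\pi[a\le h]-\pi'[a\le h]\big)-\big(\pi[c\le h]-\pi'[c\le h]\big).$$
So $\Phi$ has total variation at most $e$. Also $\int\Phi\le V_{\mathcal A}(I)(2|\pi|+e)$.

Partition $\mathbb R$ into intervals $Z$ of length $WV_{\mathcal A}(I)/2$. On each, the supremum of $\Phi$ is at most its mean plus its variation. Hence
$$\sum_Z\sup_Z\Phi\le4|\pi|/W+2e. \tag{2.9}$$
Moreover, (2.8) gives $\pi[h-V<y\le h]\le\Phi(h)$.

*Covering the exceptional values.* Let $\mu$ be the distribution of $(\tilde F-G_0)(s)$ on the event $\{\tilde I_K\subseteq\xi,\ \tilde F\in\mathcal A'\}$. Let $Z^+$ be the closed $8V$-neighborhood of $Z$. If $y\in Z$, then
$$M(\mathcal A',\xi,\rho)\le\mu[y-8V,y+8V],\qquad M^*\ge\mu(Z^+).$$
The second inequality uses $8V\le WV_{\mathcal A}(I)/2$.

Thus (2.7) implies $\mu[y-8V,y+8V]>\lambda\mu(Z^+)$. A $V$-separated set of such values in $Z$ has at most $17/\lambda$ elements. So all such values are covered by at most $17/\lambda$ intervals $(h-V,h]$ with $h\in Z$. By (2.9), the $\Theta_\xi$-mass of (2.7) is
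$$O\big(m^{-\delta}|\Theta_\xi|+m\,p_\omega(\xi)\,e\big).$$

Both $\xi$ and $\xi'$ are likely. Comparing their marginals with $\sigma^\pm$ shows that $e$ is at most $m^2$ times the contribution of $(I,\omega,\mathcal A')$ to $\mathcal E$. Summing over $I,\omega,\mathcal A',\xi$ and $W$, the failure probability is
$$O\big((m^{-\delta}+\mathcal S+m^3\mathcal E)\log m\big).$$
By Lemma 2.5, its average is at most $\delta^4$ if we choose $T$ large, then $\eta$ small, and then $K$ large. ∎

**Lemma 2.7.** *The clique $\mathcal K$ is defined with probability at most $0.05$.*

*Proof.* We exclude five events, each of probability at most $0.01$, and show that $\mathcal K$ cannot be defined outside them.

*Choosing the depths.* By Lemmas 2.3, 2.4 and 2.6, after excluding three events we have at most $2000\delta K$ irregular steps, at least $K'$ branching depths, and at most $100\delta^4KQ/R$ failing pairs. For large $T$, we have $K'\ge6K/\delta$.

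Among the first $K'$ branching depths, consider the runs $q_0<\dots<q_K$ of consecutive ones. There are at least $K'/2$ runs. Their average span $q_K-q_0$ is at most $2KQ/K'\le\delta Q/3$. Each pair $(q,j)$ occurs as $(q_j,j)$ in at most one run, so a run contains on average at most $1200\delta^2K\le\delta K/3$ failing pairs. Fix a run with span at most $\delta Q$ and at most $\delta K$ failing pairs.

*An upper bound.* Put $\rho_j=\rho(\mathcal A_{q_j+R},I_{j+1})$. Let $W_0=1$, and let $W_{j+1}$ be the largest power of two not exceeding $\rho_j$. Set $M_j=M(\mathcal A_{q_j},I_j,W_j)$.

The class $\mathcal A_{q_K}$ contains two curves that cross over $I_K$, so $V_{\mathcal A_{q_j+R}}(I_{j+1})>0$ for all $j<K$. Also $M_{j+1}\le M(\mathcal A_{q_j+R},I_{j+1},\rho_j)$. Apply (2.6) at all but $O(\delta K)$ steps, and (2.5) at the others. This gives
$$M_K\le m^{(-\kappa/2+O(\delta))K}\,P(\mathcal A_{q_0})\prod_{j<K}\rho_j^{-1}, \tag{2.10}$$
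where $P(\mathcal A)=P[\tilde F\in\mathcal A]$.

For a possible value $x$ of $I_K$, let $\Omega(x)$ be the sum of $P(\mathcal A_{q_0})\prod_j\rho_j^{-1}$, evaluated along the path to $x$, over all increasing depth sequences of span at most $\delta Q$ and all classes of depth $q_K$. There are at most $Q2^{\delta Q}$ depth sequences, and each class of depth $q_0$ has at most $2^{\delta Q}$ subclasses of depth $q_K$. By (2.4),
$$\sum_x\Omega(x)\le Q\,4^{\delta Q}m^{2\delta K}=m^{O(\delta K)}.$$
Excluding a fourth event by (2.1), we obtain from (2.10)
$$M_K\le m^{(-\kappa/2+O(\delta))K}P(I_K). \tag{2.11}$$

*A lower bound.* Given $I_K$ and $F$, let $C_q$ be the set of curves in $\mathcal A_q$ that cross $F$ over $I_K$. The fifth event is that some $C_q$ has probability less than $1/(100NQ)$ given $I_K$, and yet contains another sample member. By independence of the sample, this event has probability at most $0.01$.

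Since $q_K$ is branching, $C_{q_K}$ does contain another sample member. Hence
$$M_K\ge\frac{P(I_K)}{100NQ}=m^{-O(\delta K)}P(I_K).$$
This contradicts (2.11) when $\delta$ is small in terms of $\kappa$. ∎

### 2.4. The result

**Theorem 2.8.** *For every $\kappa\in(0,1]$ there is $\delta_0>0$ such that, for all $0<\delta\le\delta_0$, $b$ and $D_0$, the following holds for all sufficiently large $L$. If a system of height $L$ and defect at most $\delta$ carries functions that are approaching over its root, then it has a subsystem of height at least $D_0$ and defect at most $4\delta$ whose functions do not cross over its root.*

*Proof.* Return to the unrounded sample, and take $K$ large enough that $D\ge D_0$. By Lemma 2.7, the index $\iota$ lies outside all selected cliques with probability at least $0.9$.

Order the sample members outside these cliques by pointwise comparison over $I_K$, breaking ties between equal functions by index. Two members are incomparable exactly when they cross. By maximality there is no antichain of size $N_1$, so Dilworth's theorem partitions these members into fewer than $N_1$ chains. Together with the union of the selected cliques, this divides the sample into at most $N_1$ groups.

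The uniform distribution on the group containing $\iota$ defines a subsystem with root $I_K$ and height $D$. We bound its expected defect. Let $Y=X_{i_0+KT+D}$, and condition on $(i_0,I_K)$.

Let $f$ be the distribution of $Y$, and $\hat f$ its distribution given the sample. Then $\hat f$ is an average of $N$ independent distributions with mean $f$. The mutual information between $Y$ and the sample is therefore at most
$$\log_b\Big(1+\sum_y\frac{\operatorname{Var}\hat f(y)}{f(y)}\Big)\le\log_b(1+b^D/N)\le1.$$
Revealing the group costs at most $\log_bN_1\le\delta D+1$ more. The expected frequency of bad pairs is unaffected by this conditioning.

For large $L$, the expected defect is thus at most $(1+o(1))\delta+\delta+2/D\le3\delta$. Since the group is a chain with probability at least $0.9$, some chain gives defect at most $4\delta$. ∎

## 3. Bounding the complexity of a level

### 3.1. A packing theorem

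Let $\Gamma$ be a $(d,p)$-family. From now on, constants may depend on $d$ and $p$.

A *$k$-vertex* is a crossing point with exactly $k-1$ curves below it. The vertices of the $k$-level are the $k$-vertices and the $(k+1)$-vertices. An abscissa $t$ is *generic* if no vertex lies over it, and then $S(t)$ denotes the set of the $k$ lowest curves at $t$.

For an interval $I$ with generic endpoints, a curve is *active* in $I$ if it passes through a $k$-vertex over $I$. Let $w(I)$ be the number of active curves, and put
$$\operatorname{diam}(I)=\max_{t,t'\in I\text{ generic}}|S(t)\setminus S(t')|.$$

**Theorem 3.1.** *For every $\varepsilon>0$, among any $m$ openly disjoint subintervals of $I$ there is one, $J$, with $w(J)=O(m^{-1+\varepsilon})\,w(I)$.*

If there are $m$ $k$-vertices, place each in its own small interval. Theorem 3.1 gives $2=O(m^{-1+\varepsilon}n)$, which proves Theorem 1.1. The rest of this section proves Theorem 3.1.

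### 3.2. Chords of a level

A subfamily $\mathcal F\subseteq\Gamma$ is *sorted over $I$* if each member is a single arc over $I$ and, for each $s\le d$, no two of the functions $F_s$, for $F\in\mathcal F$, cross over $I$. We say that $G$ crosses $F$ *upward* over $[t,t']$ if $G-F$ is negative at $t$ and positive at $t'$. Downward crossings are defined symmetrically.

**Lemma 3.2.** *Let $\mathcal F$ be sorted over $I$, and let $G\in\Gamma$. Suppose that $G$ crosses members of $\mathcal F$ alternately upward and downward over $r$ openly disjoint subintervals of $I$, listed from left to right. Then $r\le c_0:=p(d+1)$.*

*Proof.* At most $p-1$ of the intervals have a breakpoint of $G$ in their interior. So it suffices to show that $r\le d$ when $G$ is a single arc.

Suppose that $g=G_s$ alternately crosses $f_1,\dots,f_r\in\{F_s:F\in\mathcal F\}$. Choose a zero $z_i$ of $g-f_i$ in the $i$th interval. Consider an upward crossing $i$, followed by a downward crossing $i+1$, and let $f$ be the higher of $f_i$ and $f_{i+1}$.

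Then $g-f\le0$ at both $z_i$ and $z_{i+1}$, and $g-f>0$ somewhere between them. So $(g-f)'$ is positive at some point of $(z_i,z_{i+1})$ and negative at a later one. The opposite case is symmetric.

Thus $G_{s+1}$ has $r-1$ alternating crossings with $\{F_{s+1}:F\in\mathcal F\}$, over openly disjoint intervals. There are no crossings for $s=d$, so $r\le d$. ∎

In particular, any two curves cross at most $s_0=O(1)$ times.

A *chord* of $F$ is an interval with generic endpoints at both of which $F$ is the $k$th lowest curve.

**Lemma 3.3.** *Let $\mathcal F$ be sorted over $I$. If $C_1,\dots,C_r\subseteq I$ are disjoint chords of members of $\mathcal F$, then $\sum_a\operatorname{diam}(C_a)=O(w(I))$.*

*Proof.* Only curves active in $I$ can enter or leave $S(t)$, so we consider only those. List the chord endpoints as $t_1<\dots<t_{2r}$. Let $F^i\in\mathcal F$ be the $k$th lowest curve at $t_i$, and put $S_i=S(t_i)$.

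If $F^{i+1}\ge F^i$ over $I$, every curve of $S_i\setminus S_{i+1}$ crosses $F^i$ upward over $[t_i,t_{i+1}]$. Mark these curves *up* at index $i$. If $F^{i+1}\le F^i$, every curve of $S_{i+1}\setminus S_i$ crosses $F^i$ downward. Mark these curves *down*.

By Lemma 3.2, we can extend the marks of each curve to all indices with at most $c_0$ changes. Let $U_i$ be the set of curves marked up at $i$, and put
$$\Delta_i=|S_i\cap U_i|-|S_{i+1}\cap U_i|.$$
Equally many curves enter and leave. Either all leaving curves belong to $U_i$, or no entering curve does, so $\Delta_i\ge0$. For a chord both statements hold, and $\Delta_i=|S_i\setminus S_{i+1}|$. The contribution of one curve telescopes over each run of up marks, so
$$\sum_i\Delta_i\le(c_0+1)w(I).$$

Now let $[t_i,t_{i+1}]$ be a chord of $F$, and let $t$ be a generic point in it. At $t$, every curve of $S_i\setminus S(t)$ is above every curve of $S(t)\setminus S_i$. So either all of the former are above $F$, or all of the latter are below it. Hence at least $|S_i\setminus S(t)|$ curves change sides of $F$ between $t_i$ and $t$.

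At most $2\Delta_i$ of them lie on different sides of $F$ at $t_i$ and $t_{i+1}$. The others cross $F$ in both directions within the chord. By Lemma 3.2, a curve does this in at most $c_0$ chords. Finally, the diameter of the chord is at most $2\max_t|S_i\setminus S(t)|$. Summing over the chords proves the lemma. ∎

We use the standard fact that the lower envelope of $r$ continuous functions, any two meeting at most $s$ times, has at most $\lambda_s(r)=O_s(r\log(r+1))$ edges [SA95].

**Lemma 3.4.** *If $I$ is partitioned into $m\ge2$ intervals $J$ and $\operatorname{diam}(I)<w(I)/m$, then $\sum_Jw(J)=O(w(I)\log m)$.*

*Proof.* Put $w=w(I)$. Since $w>0$, the diameter is at least $1$, so $w>m$. Fix a generic $t_0\in I$, and let $U$ be the set of active curves outside $S(t_0)$. A curve of $U$ that is active in $J$ belongs to $S(t)$ for some $t\in J$. It then has fewer than $w/m$ curves of $U$ below it.

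Sample $U$ independently with probability $\theta=m/(2w)$. The curve appears over $J$ on the lower envelope of the sample with probability at least $\theta/2$. The expected number of such appearances, over all curves and all $J$, is $O(m\log m)$. So $U$ contributes $O(w\log m)$. The curves in $S(t_0)$ are handled with upper envelopes. ∎

### 3.3. From a counterexample to a system

Let $\alpha(m)$ be the supremum of $\min_Jw(J)/w(I)$, over all $(d,p)$-families, all $k$, all $I$ with $w(I)>0$, and all choices of $m$ openly disjoint subintervals $J$. The function $\alpha$ is nonincreasing. Grouping consecutive intervals shows that $\alpha(mm')\le\alpha(m)\alpha(m')$.

Suppose that Theorem 3.1 is false. By Fekete's lemma, there is then $\gamma\in(0,1]$ such that
$$2^{-(1-\gamma)g}\le\alpha(2^g)\le2^{-(1-\gamma-o(1))g}. \tag{3.1}$$
For each power of two $\Lambda$, choose a family and an interval $I_*$, partitioned into $2^\Lambda$ *leaves*, each satisfying
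$$w(J)\ge2^{-(1-\gamma)\Lambda-1}w(I_*).$$
Build the complete binary tree on these leaves. Choose a leaf $X$ uniformly, and then a curve $F$ uniformly from those active in $X$. Write $X^{(i)}$ for the ancestor of $X$ at binary depth $i$.

In this subsection entropies are in bits, except in defects. We have
$$H(X\mid F)=H(X)+H(F\mid X)-H(F)\ge\gamma\Lambda-1. \tag{3.2}$$

**Lemma 3.5.** *For uniform $i\in\{0,\dots,\Lambda-g\}$, the inequality*
$$\operatorname{diam}(X^{(i+g)})\ge2^{-(1-\gamma/2)g}\,w(X^{(i)})$$
*holds with probability tending to $1$, as first $\Lambda\to\infty$ and then $g\to\infty$.*

*Proof.* Put $Y_g=\log_2\big(w(X^{(i)})/w(X^{(i+g)})\big)\ge0$. Telescoping gives $\mathbb EY_g\le(1-\gamma)g+o(1)$.

Let $g_1=g-\lfloor\sqrt g\rfloor$. By the definition of $\alpha$, fewer than $2^{g_1}$ of the $2^g$ descendants of a node have activity ratio greater than $\alpha(2^{g_1})$. By (3.1), $Y_g\ge(1-\gamma-o(1))g$ with probability $1-o(1)$. Together with the bound on the mean, this shows that $Y_g\le(1-3\gamma/4)g$ with probability $1-o(1)$.

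Apply this conclusion also with $g_2=\lfloor\gamma g/4\rfloor$. With probability $1-o(1)$, the $2^{g_2}$ descendants $J$ of $I=X^{(i+g)}$ satisfy
$$\sum_Jw(J)\ge2^{3\gamma g_2/4-1}w(I).$$
For large $g$, Lemma 3.4 then forces $\operatorname{diam}(I)\ge2^{-g_2}w(I)$. Combine this with the bound on $Y_g$. ∎

Given $r$, keep only the depths divisible by $r$. This gives a tree with $b=2^r$. Use the descent probabilities
$$p(J\mid I,F)=\Pr[X\subseteq J\mid X\subseteq I,F].$$
Given $A$, call a node $J$ *thin* if it has no $A$th ancestor in this tree, or if this ancestor $I$ satisfies
$$\operatorname{diam}(J)<b^{-(1-\gamma/2)A}w(I).$$
Put $\kappa=\gamma/4$. A pair $(J,F)$ is *bad* if $J$ is thin, or if the base-$b$ entropy of the next step is less than $\kappa$.

**Lemma 3.6.** *For every $\delta>0$ there is $r$ such that, for all sufficiently large $A$, there are arbitrarily tall systems of defect at most $\delta$, each of whose curves is a single arc over the root.*

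*Proof.* For a power of two $r$ and a uniformly random multiple $i<\Lambda$ of $r$, let $h_r\in[0,1]$ be the entropy of $X^{(i+r)}$ given the observed values of $X^{(i)}$ and $F$, divided by $r$. By (3.2), $\mathbb Eh_r\ge\gamma-o(1)$.

For a power of two $L$, couple a block of length $r$ with the block of length $Lr$ containing it. By the chain rule, $h_{Lr}$ is the conditional expectation of $h_r$ given $F$ and the root of the longer block. Hence
$$\mathbb E(h_r-h_{Lr})^2=\mathbb Eh_r^2-\mathbb Eh_{Lr}^2.$$
Pass to a subsequence of $\Lambda$ along which $\mathbb Eh_r^2$ converges for every $r$. The limits are nonincreasing in $r$. So we can fix $r$ such that, for every $L$, the displayed difference is at most $\delta\gamma^3/200$ once $\Lambda$ is large.

Let $E$ be the event that $h_{Lr}\ge\gamma/2$ and that $F$ has no breakpoint interior to the root of the longer block. We claim that $\Pr[E]\ge\gamma/4$ for large $\Lambda$.

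Stop the descent at the first block root without an interior breakpoint, or at the leaf. Given $F$, the stopping node has at most $1+p\Lambda2^{Lr}$ possible values, so its entropy is $o(\Lambda)$. Thus blocks with a breakpoint contribute $o(1)$ to $\mathbb Eh_{Lr}$, and the claim follows.

The event $E$ depends only on $F$ and the root. So conditioning on $E$ and on the root gives a system of height $L$. Its expected defect has three contributions.

- Low-entropy pairs contribute at most $(4/\gamma)(16/\gamma^2)\delta\gamma^3/200<\delta/3$, by Markov's inequality.
- Thin nodes contribute at most $\delta/3$ for large $A$ and $\Lambda$, by Lemma 3.5.
- Before conditioning on $E$, the descent from the root is uniform. Revealing whether $E$ holds costs at most one bit, so the loss of entropy contributes at most $4/(\gamma Lr)$.

For large $L$, some root therefore gives defect at most $\delta$. ∎

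### 3.4. Putting it together

*Proof of Theorem 3.1.* Assume (3.1). Choose $\delta$ so that $\delta_*=4^d\delta$ is at most both $\gamma/1000$ and the constant $\delta_0$ of Theorem 2.8. Fix $r$ as in Lemma 3.6, then a large $A$, and then a sufficiently tall system.

The functions $F_d$ do not cross. Whenever the functions $F_{s+1}$ do not cross, they are linearly ordered pointwise. The derivatives $F_s'$ have the same order, so the functions $F_s$ are approaching. Apply Theorem 2.8 for $s=d-1,\dots,0$. We obtain a system of height $L\ge2A$ and defect at most $\delta_*$, whose set of curves $\mathcal F$ is sorted over its root.

Put $\ell=\lceil\gamma A/10\rceil$. Choose $i$ uniformly from $\{0,\dots,L-A-1\}$, and consider
$$I=X_i,\qquad I'=X_{i+A-\ell},\qquad I''=X_{i+A}.$$
Call $I'$ *useful* if its interior contains a chord of a member of $\mathcal F$ with diameter at least $b^{-(1-\gamma/2)A}w(I)$.

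The node $I''$ is thin with probability at most $2\delta_*$. By Lemma 2.2, it is the first or last node of its depth with $p(\cdot\mid I',F)>0$ with probability at most $16\delta_*+o(1)$, as $A\to\infty$.

If neither happens, $F$ has $k$-vertices over $I'$ on both sides of $I''$. On one side of each such vertex, $F$ is the $k$th lowest curve. So $F$ has a chord that contains $I''$ and lies in the interior of $I'$. Thus $I'$ is useful with probability at least $1-20\delta_*$.

Let $Z$ be the largest number of useful nodes $I'$ under a single $I$. In base $b$,
$$(1-2\delta_*)(A-\ell)\le H(I'\mid i,I)\le1+20\delta_*(A-\ell)+\log_bZ.$$
For large $A$, this gives $Z\ge b^{(1-\gamma/4)A}$. The corresponding chords are disjoint, and their diameters sum to at least $b^{\gamma A/4}w(I)$. This contradicts Lemma 3.3. ∎

## 4. Applications

### 4.1. Polynomials, circles and conics

**Theorem 4.1.** *Consider $n$ $x$-monotone arcs in general position, all taken from graphs of polynomials of degree at most $d$, or all taken from conics and lines. For every $k$, the number of crossing points with exactly $k$ arcs below them is $O(n^{1+\varepsilon})$.*

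*Proof.* Trim the arcs, keeping all crossings and their levels, so that they are compact and have no vertical tangents. Extend each at both ends by steep upward segments to a common interval. For sufficiently steep generic segments, the original crossings keep their levels. It remains to bound the order of the arcs.

For polynomials and segments, take $u_s$ to be the $s$th derivative of $u$.

A conic arc that is not a segment is a quadratic polynomial, or a linear function plus either $\pm\sqrt{q(t)}$ with $\deg q\le2$ or $c/(t-a)$. In each case $u''$ does not vanish, and direct differentiation shows that $q_u=|u''|^{-2/3}$ is a polynomial of degree at most two.

Let $C$ exceed all values of all the $q_u$ on their arcs. Put $u_1=u'$ and
$$u_2=\begin{cases}C-q_u&\text{if }u''>0,\\0&\text{if }u''=0,\\q_u-C&\text{if }u''<0.\end{cases}$$
The functions $u_2$ are ordered exactly as the $u''$ are. With $u_3=u_2'$ and $u_4=u_2''$, the order is at most four. Apply Theorem 1.1. ∎

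### 4.2. Shallow and approximate levels

**Theorem 4.2.** *Let $\Gamma$ be a $(d,p)$-family of $n$ curves, any two crossing at most $s=O(1)$ times, and let $1\le k<n$.*

*(a) The $k$-level has $O(\lambda_s(\lceil n/k\rceil)\,k^{1+\varepsilon})$ vertices. For graphs of quadratic polynomials this is $O(nk^\varepsilon)$.*

*(b) If $1\le v\le k$ and $k+v<n$, there is a chain of $O(\lambda_s(\lceil n/k\rceil)(k/v)^{1+\varepsilon})$ subarcs of the curves, joined by vertical segments, that runs between the levels $k$ and $k+v$ over the whole domain.*

*Proof.* We first make the usual reduction to $n=O(k)$. For $j\le n/2$, there are $O(j^2\lambda_s(\lceil n/j\rceil))$ vertices of level at most $j$ [CS89, Sha91]. So if $n\ge6k$, some $j\in(2k,3k]$ has $O(k\lambda_s(\lceil n/k\rceil))$ $j$-vertices.

Cut the domain into $O(\lambda_s(\lceil n/k\rceil))$ intervals, each containing at most $k$ of them. Over one interval, at most $4k$ curves are ever among the $j$ lowest, and the others can be deleted. Part (a) now follows from Theorem 1.1 and $\lambda_2(r)=2r-1$.

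For (b), consider the $v+1$ curves currently at levels $k,\dots,k+v$. Follow the one that remains in this band longest, and repeat when it leaves. During each completed stage, all $v+1$ curves leave the band. So at least half of them pass through $k$-vertices, or at least half pass through $(k+v+1)$-vertices. By Theorem 3.1, there are $O((k/v)^{1+\varepsilon})$ stages per interval. ∎

### 4.3. Moving points and sections of levels

**Corollary 4.3.** *Assume general position, and fix the dimension and the degree.*

*(a) If $n$ points move polynomially on a line, their median changes $O(n^{1+\varepsilon})$ times.*

*(b) If $n$ points and a query point move polynomially in Euclidean space, the set of $k$ nearest neighbors of the query changes $O(n^{1+\varepsilon})$ times, for every $k$.*

*(c) A polynomially parametrized curve in the base space passes between faces of the projected $k$-level of $n$ non-vertical hyperplanes $O(n^{1+\varepsilon})$ times.*

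*Proof.* Apply Theorem 1.1 to the positions, to the squared distances, and to the heights of the hyperplanes along the curve, respectively. ∎
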